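\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{letterthm}{Theorem}
\newtheorem{lettercor}[letterthm]{Corollary}
\renewcommand{\theletterthm}{\Alph{letterthm}}
{\theoremstyle{definition}\newtheorem*{definition*}{Definition}}

\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\T}{\mathbb{T}}\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\bN}{\mathbf{N}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cJ}{\mathcal{J}}
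\newcommand{\ot}{\otimes}\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\vphi}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\begin{center}
{\Large\bf Rigidity for the von Neumann algebras of\\[0.5ex] simple algebraic groups over global fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that the group of rational points of a simply connected, absolutely almost simple algebraic group over a global field, taken modulo its center, is W$^*$-superrigid. There is no restriction on the rank or on the characteristic. In particular, for every $n \geq 2$ and every global field $k$, the II$_1$ factor $L(\PSL_n(k))$ remembers the group, and hence the field. Its fundamental group is trivial and all its outer automorphisms come from the group. The proof views the group as a lattice in its adelic group and draws its rigidity from the existence of infinitely many places.
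\end{abstract}

\section{Introduction and statement of the main results}

A countable group $\Gamma$ is W$^*$-superrigid if it can be recovered, among all countable groups, from its von Neumann algebra $L\Gamma$. Amenable icc groups are as far as possible from having this property \cite{Co76}, and the free groups fail to have it as well \cite{OA26c}. The first W$^*$-superrigid groups were found in \cite{IPV10}, and the first ones with property~(T) in \cite{CIOS21}. They are generalized wreath products and wreath-like products, built to suit Popa's deformation/rigidity theory.

The problem goes back to Connes \cite{Co94} and was motivated by the rigidity of arithmetic groups. Property~(T) alone does not imply W$^*$-superrigidity, see \cite{Zh26}. But it was recently proved in \cite{OA26a,OA26b} that icc lattices with property~(T) in finite products of simple groups over local fields of characteristic zero are W$^*$-superrigid. That work, which is the closest to ours, constructs noncommutative boundary maps by a detailed analysis of flag varieties.

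Another line of research uses the ambient locally compact group directly. In \cite{BDV17}, coactions of locally compact groups were turned into a rigidity tool, leading to W$^*$ strong rigidity for free irreducible actions of products of rank one groups. There, a Cartan subalgebra reduces the problem to a cocycle superrigidity theorem. For the group factors of irreducible lattices in such products, primeness was proved in \cite{DHI16}.

In this article we develop the cocycle argument of \cite[Section 4]{BDV17} in the absence of a Cartan subalgebra, and we apply it to groups such as $\PSL_2(\Q)$, $\PSL_3(\Q)$ and $\PSL_n(\F_p(t))$. These groups are not finitely generated and do not have property~(T), so they lie outside the scope of \cite{OA26a,OA26b}. We denote by $u_\gamma \in L\Gamma$ and $v_s \in L\Lambda$ the canonical unitaries.

\begin{letterthm}\label{thm.main}
Let $k$ be a global field and let $\bG$ be a simply connected, absolutely almost simple algebraic group over $k$. Let $\Gamma$ be the quotient of $\bG(k)$ by its center.

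If $\Lambda$ is any countable group, $r > 0$ and $\Phi : L\Lambda \to (L\Gamma)^r$ is a $*$-isomorphism, then $r = 1$ and there exist a group isomorphism $\delta : \Lambda \to \Gamma$, a character $\chi : \Lambda \to \T$ and a unitary $w \in L\Gamma$ such that
$$\Phi(v_s) = \chi(s) \, w \, u_{\delta(s)} \, w^* \quad\text{for all } s \in \Lambda .$$
\end{letterthm}

The group $\bG$ may be anisotropic over $k$. It may also be $\operatorname{SL}_2$, in which case $\Gamma$ has the Haagerup property.

\begin{lettercor}\label{cor.main}
Let $k,k'$ be global fields and $n,n' \geq 2$.
\begin{enumerate}
\item We have $L(\PSL_n(k))^r \cong L(\PSL_{n'}(k'))$ if and only if $r = 1$, $n = n'$ and $k \cong k'$. In particular, these factors have trivial fundamental group.
\item The natural map $\Out(\PSL_n(k)) \to \Out(L(\PSL_n(k)))$ is an isomorphism. For instance, $\Out(L(\PSL_2(\Q))) \cong \Q^\times/(\Q^\times)^2$.
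\item If $\Gamma$ is as in Theorem \ref{thm.main} and $C^*_r(\Lambda) \cong C^*_r(\Gamma)$, then $\Lambda \cong \Gamma$.
\end{enumerate}
\end{lettercor}

Let $V$ be the set of places $v$ for which $\bG(k_v)$ is noncompact, and let $G_v$ be the quotient of $\bG(k_v)$ by its center. For $I \subset V$, denote by $G_I$ the restricted product of the $G_v$, $v \in I$. Then $\Gamma$ is a lattice in $G = G_V$. The isomorphism $\Phi$ defines an $L\Lambda$-$L\Gamma$-bimodule $\cH$. We write $\rho_\gamma \xi = \xi u_\gamma^*$, so that $v$ and $\rho$ are commuting unitary representations of $\Lambda$ and $\Gamma$ on $\cH$.

\begin{definition*}
A \emph{spectral pair} over $G_I$ consists of a homomorphism $\delta : \Lambda \to G_I$ and a projection valued measure $P$ on $G_I$, acting on $\cH$, such that
$$v_s P(E) v_s^* = P(\delta(s) E) \quad\text{and}\quad \rho_\gamma P(E) \rho_\gamma^* = P(E\gamma^{-1})$$
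for all $s \in \Lambda$, $\gamma \in \Gamma$ and all Borel sets $E \subset G_I$.
\end{definition*}

The conclusion of Theorem \ref{thm.main} amounts to the existence of a spectral pair for which $P$ has an atom. The main step towards it is the following result.

\begin{letterthm}\label{thm.finite}
In the setting of Theorem \ref{thm.main}, there is a spectral pair over $G_F$ for every nonempty finite subset $F \subset V$.
\end{letterthm}

We prove Theorem \ref{thm.finite} on the self-coupling $\overline{\cH} \ot \cH$. This is the counterpart of Furman's self-coupling \cite{Fu99} and of the comultiplication method of \cite{IPV10}, see also \cite{IPR19,OA26a}. As in \cite{MS04} and \cite[Theorem 4.1]{BDV17}, if one factor of $G$ is unbounded in the direction of $G_F$, then the complementary factor fixes a state on a boundary. Since $V$ is infinite, we can let the complementary factor exhaust $G$, and the second alternative becomes impossible. This replaces the negative curvature used in those papers.

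The outcome is an intertwiner between a representation of $\Gamma$ and a representation of $\Lambda$, each tensored with $\cH$. We turn it into a spectral pair by a locally compact version of an argument of Etingof and Gelaki \cite{EG01}. Property~($\tau$) then lets us pass from finitely many places to all but finitely many. The remaining places force $P$ to be atomic, by a weak compactness argument in the spirit of \cite{OP07,BIP18}. We do not use the results of \cite{OA26a,OA26b}.

\section{The adelic group}\label{sec.adelic}

The set $V$ contains all but finitely many places. For nonarchimedean $v \in V$, fix a compact open subgroup $K_v < G_v$, equal to the image of $\bG(\mathcal{O}_v)$ for almost all $v$. When $I$ consists of nonarchimedean places, write $K_I = \prod_{v \in I} K_v$. We call $I \subset V$ \emph{proper} if $\emptyset \neq I \neq V$. The image of $\gamma \in \Gamma$ in $G_I$ is denoted by $\gamma_I$, or by $\gamma$ when $I$ is clear. If $S \subset V$ is finite and contains the archimedean places of $V$, we put
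$$\Gamma_S = \{\gamma \in \Gamma \mid \gamma_{V \setminus S} \in K_{V \setminus S}\} .$$
These subgroups increase to $\Gamma$. The next proposition collects everything that we need to know about $\Gamma$.

\begin{proposition}\label{prop.facts}
\begin{enumerate}
\item $\Gamma$ is a lattice in $G$. If $I$ is proper, $\Gamma \to G_I$ is injective with dense image.
\item Every $G_I$ is unimodular. It has no nontrivial compact or abelian normal subgroup, and no nontrivial element with open centralizer. Each open subgroup of $G_I$ has the form $G_J \times L$, with $J \subset I$ and $L$ compact open in $G_{I \setminus J}$. The Haar measures of the compact open subgroups of $G_I$ are bounded.
\item If $F \subset V$ is finite and nonempty, there are a compact $G_F$-space $Z$ without invariant probability measure and a map $\eta : G_F \to \Prob(Z)$ such that, for all $g,g' \in G_F$,
$$\eta(ghg') - g \cdot \eta(h) \to 0 \quad\text{weakly$^*$ as } h \to \infty .$$
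\item $\Gamma$ is icc, has trivial amenable radical and is not inner amenable.
\item There are a finite nonempty $S_0 \subset V$ containing the archimedean places of $V$, a finite set $\Sigma \subset \Gamma_{S_0}$ and $\kappa > 0$ with the following properties. For $v \notin S_0$, the subgroup $K_v$ is maximal compact. In every unitary representation of $K_{V \setminus S_0}$, every vector $\xi$ lies at distance at most $\kappa \max_{\gamma \in \Sigma} \|\gamma \xi - \xi\|$ from an invariant vector.
\end{enumerate}
\end{proposition}

\begin{proof}
1.\ This is reduction theory and strong approximation, see \cite[I.3.2 and II.6.8]{Ma91}. Passing to the quotient by the compact center of the adelic group preserves both statements.

2.\ Each $G_v$ is a simple, unimodular, nonamenable group \cite[I.1.5 and I.2.3]{Ma91}. So the closed normal subgroups of $G_I$ are the $G_J$. Open subgroups of $\bG(k_v)$ are Zariski dense, which gives the statement on centralizers.

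Proper open subgroups of $G_v$ are compact \cite{Pr82}, and $G_v$ has finitely many conjugacy classes of maximal compact subgroups. For almost all $v$, the group $K_v$ is hyperspecial, and hence has maximal volume among the compact subgroups \cite[3.8.2 and 3.9.1]{Ti79}. This gives the bound on Haar measures. Let $O < G_I$ be open, with projections $O_v$. If $O_v = G_v$, then $O \cap G_v$ is open and normal in $G_v$, so $G_v \subset O$. The other $O_v$ are compact, and almost all of them equal $K_v$. So $O$ has the stated form.

3.\ This is the proper proximality of $G_F$, see \cite[Section 4]{BIP18}. We recall the construction. Let $\beta$ run through the simple relative roots of the groups $G_v$, $v \in F$, and let $Z_\beta$ be the flag variety of the corresponding maximal parabolic subgroup. The Cartan decomposition of $h$ provides a number $\ell_\beta(h) \geq 0$, the value of $\beta$ on the Cartan projection, and an attracting point $z_\beta(h) \in Z_\beta$. The function $\ell = \sum_\beta \ell_\beta$ is proper. For fixed $g,g'$, the difference $\ell_\beta(ghg') - \ell_\beta(h)$ is bounded, and the distance between $z_\beta(ghg')$ and $g z_\beta(h)$ tends to zero as $\ell_\beta(h) \to \infty$, see \cite{Be97}. Take $Z = \bigsqcup_\beta Z_\beta$ and let $\eta(h)$ give mass $\ell_\beta(h)/\ell(h)$ to $z_\beta(h)$, with an arbitrary choice when $\ell(h) = 0$.

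4.\ By 1 and 2, a nontrivial normal subgroup of $\Gamma$ is dense in $G_v$. So it is nonamenable and has trivial centralizer. An element with finite conjugacy class has an open centralizer in $G_v$, so $\Gamma$ is icc. By \cite{TD14}, an inner amenable linear group has a nontrivial normal subgroup $N$ for which the quotient by the centralizer of $N$ is amenable. So $\Gamma$ is not inner amenable.

5.\ There is a place $w$ such that $G_w$ has spectral gap on $L^2(G/\Gamma) \ominus \C 1$. If $\bG$ has absolute rank at least two, take a place where $\bG$ splits and use property~(T). In type $A_1$, this is property~($\tau$), which follows from \cite{GJ78,JL70}. Choose a large $S_0$ containing $w$. As a representation of $G_{S_0}$, the space $L^2(G/\Gamma)$ is induced from the representation of the lattice $\Gamma_{S_0}$ on $L^2(K_{V \setminus S_0})$. So $L^2(K_{V \setminus S_0}) \ominus \C 1$ has no almost invariant vectors for $\Gamma_{S_0}$, and 5 follows.
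\end{proof}

\section{Irreducibility on both sides of the bimodule}\label{sec.irred}

{\bf Notations.} From now on, fix $\Phi$ as in Theorem \ref{thm.main}. Put $N = L\Gamma$ and $\cR = M_m(\C) \ot N$. We identify $M = L\Lambda$ with $q \cR q$, where $q$ is a projection of unnormalized trace $r$. Since $M$ is a factor, $\Lambda$ is icc. We have $\cH = q(\C^m \ot \ell^2(\Gamma))$, and the commutant of $M$ is $\rho(\Gamma)''$. The dimensions of $\cH$ over $\Gamma$ and over $\Lambda$ are $r$ and $1/r$. Tracial states are denoted by $\tau$, and all representations are unitary and separable.

For representations $\sigma$ of $\Gamma$ on $E$ and $\pi$ of $\Lambda$ on $\cK$, define representations of $\Lambda \times \Gamma$ by
$$\cH^\sigma = \cH \ot E \;\text{ with }\; v_s \rho_\gamma \ot \sigma(\gamma) , \qquad \cH_\pi = \cH \ot \cK \;\text{ with }\; v_s \rho_\gamma \ot \pi(s) .$$

Fix a proper $I \subset V$ and put $H = G_I$. Continuous representations of $H$, such as the left regular representation $\lambda$, are viewed as representations of $\Gamma$. Define
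$$\cP = \{X \in L^\infty(H) \ovt B(\cH) \mid X(\gamma x) = \rho_\gamma X(x) \rho_\gamma^* \text{ for all } \gamma \in \Gamma\} .$$
The group $H$ acts on $\cP$ by $\alpha_g(X)(x) = X(xg)$. The fixed point algebra is $M$, embedded as the constant functions. The algebra $\cP$ is an amplification of $L^\infty(H) \rtimes \Gamma$, with canonical $\alpha$-invariant trace
$$\Tr(X) = \tau\Bigl(\int_H \alpha_g(X) \, dg\Bigr) .$$

\begin{lemma}\label{lem.gamma}
\begin{enumerate}
\item If $\sigma$ is a representation of $\Gamma$ on $E$, every measurable $\Gamma$-equivariant map $f : H \to E$ is a.e.\ equal to a continuous map.
\item $M' \cap \cP = \C 1$.
\item If $\sigma$ is a continuous representation of $H$, the commutant of $\cH^\sigma$ is $1 \ot \sigma(H)'$.
\end{enumerate}
\end{lemma}

\begin{proof}
1.\ Since $\Gamma$ is dense, the functions $\|f(x)\|$ and $\|f(xg) - f(x)\|$ are a.e.\ constant in $x$. The second constant tends to $0$ as $g \to e$. So $f$ is a uniform limit of its convolutions, which are continuous.

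2.\ An element of $M' \cap \cP$ is an equivariant map $f$ from $H$ to $M' \subset \ell^2(\Gamma)$, where $\Gamma$ acts by conjugation. We may take $f$ continuous. Assume that $f(e)(h) \neq 0$. For $\gamma$ close to $e$ in $H$, the element $\gamma^{-1} h \gamma$ lies in the finite set on which $|f(e)| \geq |f(e)(h)|/2$. It is also close to $h$ in $H$, so it equals $h$. Then $h$ has an open centralizer in $H$, and $h = e$. So $f(e)$ is a scalar and $f$ is constant.

3.\ If $T \in B(\cH \ot E)$ commutes with all $\rho_\gamma \ot \sigma(\gamma)$ and $\xi \in E$, the weakly continuous map
\begin{equation}\label{eq.slice}
T^\xi : x \mapsto (\id \ot \omega_{\sigma(x)\xi})(T)
\end{equation}
belongs to $\cP$. Here $\omega_\zeta$ is the vector functional of $\zeta$. If $T$ also commutes with $M \ot 1$, every $T^\xi$ is scalar by 2. So $T \in 1 \ot B(E)$, and the result follows by density of $\Gamma$.
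\end{proof}

We need a similar statement for $\Lambda$, although nothing is known yet about the structure of $\Lambda$.

\begin{proposition}\label{prop.lambda}
Let $(X_a)_{a \in \Lambda}$ be positive elements of $\cP$ such that $v_s X_a v_s^* = X_{sas^{-1}}$ for all $s,a \in \Lambda$ and such that $\sum_a X_a$ is bounded. Then $X_a = 0$ for all $a \neq e$.
\end{proposition}

\begin{proof}
For a subgroup $C < \Lambda$, put $\cP_C = v(C)' \cap \cP$. If $X \in \cP_C^+$, the sum $\sum_{s \in \Lambda/C} v_s X v_s^*$ is a $\Lambda$-invariant element of the extended positive cone of $\cP$. By Lemma \ref{lem.gamma}, it is a scalar $\vphi_C(X) \in [0,+\infty]$.

{\bf Step 1.} The weight $\vphi_C$ is a faithful normal $\alpha$-invariant trace, and its semifinite part is a direct sum of matrix algebras.

Take finitely many $\xi_i \in \cH$ such that the vectors $v_s \xi_i$ form a Parseval frame. For a.e.\ $x$,
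$$\vphi_C(X) \sum_i \|\xi_i\|^2 = \sum_{s \in \Lambda/C} \sum_i \langle X(x) v_s^* \xi_i , v_s^* \xi_i \rangle .$$
The right hand side is the canonical trace of $v(C)'$ evaluated at $X(x)$. So $\vphi_C$ is a trace. Every nonzero projection $p \in \cP_C$ satisfies $p \leq \vphi_C(p) 1$, so that
\begin{equation}\label{eq.atleastone}
\vphi_C(p) \geq 1 .
\end{equation}
Hence the semifinite part is atomic. We bound its blocks as in \cite{HLS81}. Let $(e_{ij})_{i,j \leq n}$ be matrix units with $c = \vphi_C(e_{11}) < \infty$. The rows $r_i = c^{-1/2} (v_s e_{i1} v_s^*)_{s \in \Lambda/C}$ satisfy $r_i r_j^* = \delta_{ij} 1$. So $\sum_i r_i^* r_i \leq 1$. The diagonal entry at the trivial coset gives $n \leq c$.

Now assume that $X_a \neq 0$ for some $a \neq e$, and let $C$ be the centralizer of $a$. It has infinite index, and $\vphi_C(X_a) < \infty$.

{\bf Step 2.} We may assume that $\cP_C$ contains a nonzero projection $p$ with $\vphi_C(p) < \infty$ and $\Tr(p) < \infty$.

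Let $p$ be a minimal central projection of $\cP_C$ with $\vphi_C(p) < \infty$. The continuous action $\alpha$ permutes such projections. So $p$ has an open stabilizer $O$, and its distinct translates are orthogonal. Their sum $z_p$ belongs to $M$, and
\begin{equation}\label{eq.volume}
\int_H \alpha_g(p) \, dg = \vol(O) \, z_p .
\end{equation}
Write $O = G_J \times L$ with $L$ compact. If $J = I$, then $p \in M$ and $\vphi_C(p) = [\Lambda : C] \, \tau(p) = \infty$, which is absurd. So $I \setminus J$ is proper, and $p$ is a function on $G_{I \setminus J}$. We replace $I$ by $I \setminus J$. The stabilizer of $p$ becomes compact, so that $\Tr(p) < \infty$ by \eqref{eq.volume}. From here on we only use $p$, and no longer the family $(X_a)$.

{\bf Step 3.} The subgroup $C$ is commensurated by $\Lambda$.

Let $p_1 \in \cP_{C_1}$ and $p_2 \in \cP_{C_2}$ be projections with $\Tr(p_1) < \infty$, $\vphi_{C_2}(p_2) < \infty$ and $p_1 p_2 \neq 0$. Then
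$$[C_1 : C_1 \cap C_2] \, \Tr(p_1 p_2 p_1) \leq \sum_{s \in \Lambda/C_2} \Tr(p_1 v_s p_2 v_s^* p_1) = \vphi_{C_2}(p_2) \Tr(p_1) < \infty .$$
Apply this to the projections $v_s \alpha_g(p) v_s^*$. We find that $z_p$ is orthogonal to $v_s z_p v_s^*$ whenever $s$ lies outside the commensurator $\Lambda_1$ of $C$. So the conjugates of $z_1 = \bigvee_{s \in \Lambda_1} v_s z_p v_s^*$ by distinct cosets of $\Lambda_1$ are orthogonal. Since $M$ is finite, $\Lambda_1$ has finite index. Since $\Lambda$ is icc, $z_1 = 1$, and hence $\Lambda_1 = \Lambda$.

{\bf Step 4.} The traces $\vphi_C$ and $\Tr$ are proportional on $\cP_C$.

For $C'$ commensurable with $C$, let $z_{C'}$ be the supremum of the projections in $\cP_{C'}$ on which both $\vphi_{C'}$ and $\Tr$ are finite. It is $\alpha$-invariant, so it belongs to $M$. Summing over cosets shows that it does not change when $C'$ is replaced by a finite index subgroup. By step~3, it is $\Lambda$-invariant, and so it equals $1$. Thus $\cP_{C'}$ is a direct sum of matrix algebras, on each of which both traces are finite.

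Put $|C'| = [C' : C \cap C'] / [C : C \cap C']$ and write $|C'| \, \vphi_{C'} = \Tr(h_{C'} \, \cdot \,)$, with $h_{C'}$ positive, nonsingular and affiliated with the center of $\cP_{C'}$. By $\alpha$-invariance, $h_{C'}$ is affiliated with $M$. If $C''$ is normal and of finite index in $C'$, then $|C''| \, \vphi_{C''}$ extends $|C'| \, \vphi_{C'}$ and is invariant under $\Ad v(C')$. So $h_{C''}$ commutes with $v(C')$ and equals $h_{C'}$. It follows that $h = h_{C'}$ is independent of $C'$.

Since $\vphi_{sCs^{-1}} \circ \Ad v_s = \vphi_C$, the operator $v_s h v_s^*$ is a scalar multiple of $h$. The two have the same distribution with respect to $\tau$, so they are equal. Hence $h$ is a scalar.

{\bf End of the proof.} Let $z \in v(C)' \cap M$ be a nonzero projection. Choose a minimal central projection $p' \in \cP_C$ with $zp' \neq 0$, and let $O'$ be its stabilizer. Since $\Tr(p') < \infty$, the group $O'$ is compact by \eqref{eq.volume}. By \eqref{eq.atleastone} and \eqref{eq.volume},
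$$1 \leq \vphi_C(zp') = h \Tr(zp') \leq h \vol(O') \, \tau(z) .$$
The numbers $\vol(O')$ are bounded by Proposition \ref{prop.facts}. So $\tau(z)$ is bounded below, and $v(C)' \cap M$ is finite dimensional. But by step~3, every conjugate of $a$ has a finite orbit under conjugation by $C$. The sums over these infinitely many orbits are linearly independent elements of $v(C)' \cap M$, a contradiction.
\end{proof}

\begin{corollary}\label{cor.full}
Let $\sigma$ be a continuous representation of $H$ and $Y : \cH^\sigma \to \cH_\pi$ an isometric intertwiner. Every intertwiner $T : \cH_\pi \to \cH_{\pi'}$ with $T = TYY^*$ is of the form $1 \ot T_e$.
\end{corollary}

\begin{proof}
Since $T$ commutes with $\rho(\Gamma)$, it has a Fourier expansion $T = \sum_{a \in \Lambda} v_a \ot T_a$. We have $\pi'(s) T_a \pi(s)^* = T_{sas^{-1}}$ and $\sum_a T_a^* T_a \leq \|T\|^2$. Put $R_a = Y^*(1 \ot T_a^* T_a) Y$. For each $\xi$, the elements $R_a^\xi \in \cP$ defined by \eqref{eq.slice} satisfy the assumptions of Proposition \ref{prop.lambda}. So for $a \neq e$, we have $(1 \ot T_a) Y = 0$, and thus $(1 \ot T_a) T^* = 0$. The Fourier coefficient at $a^{-1}$ gives $T_a T_a^* = 0$.
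\end{proof}

\section{From intertwiners to spectral pairs}\label{sec.spectral}

We keep $H = G_I$ with $I$ proper. A spectral pair $(\delta,P)$ over $H$ gives a unitary intertwiner
\begin{equation}\label{eq.Y}
Y = \int_H dP(t) \ot \lambda_t : \cH^\lambda \to \cH_{\lambda \circ \delta} .
\end{equation}
We prove a strong converse.

\begin{proposition}\label{prop.spectral}
If there is a nonzero bounded intertwiner $\cH^\lambda \to \cH_\pi$ for some representation $\pi$ of $\Lambda$, then there is a spectral pair over $H$.
\end{proposition}

Let $W$ be the unitary on $L^2(H) \ot L^2(H)$ given by $(W\xi)(x,y) = \xi(x,x^{-1}y)$. The comultiplication of $L(H)$ is $\Delta_H(a) = W(a \ot 1)W^*$. We use two classical facts, see \cite{Ey64} and \cite[Appendix]{NT79}. A unitary $a \in L(H)$ with $\Delta_H(a) = a \ot a$ belongs to $\lambda(H)$. A unitary $X \in B(\cK) \ovt L(H)$ with $(\id \ot \Delta_H)(X) = X_{12} X_{13}$ equals $\int dP(t) \ot \lambda_t$ for a unique projection valued measure $P$.

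\begin{proof}
{\bf Step 1.} There is a unitary intertwiner $Y : \cH^\lambda \to \cH_\pi$ for some $\pi$.

Let $\cT$ be the class of continuous representations $\sigma$ of $H$ for which $\cH^\sigma$ is contained in some $\cH_\pi$. It is stable under subrepresentations and countable direct sums. It is stable under tensor products, because $Y_{12} Y'_{13}$ is an intertwiner from $\cH^{\sigma \ot \sigma'}$ to $\cH_{\pi \ot \pi'}$.

It is also stable under complex conjugation. Indeed, let $B_\Gamma(\sigma)$ be the $N$-bimodule and $B_\Lambda(\pi)$ the $M$-bimodule canonically associated with $\sigma$ and $\pi$. Then $\cH^\sigma = \cH \ot_N B_\Gamma(\sigma)$ and $\cH_\pi = B_\Lambda(\pi) \ot_M \cH$. Since $\cH$ is invertible, $\cH^\sigma \subset \cH_\pi$ is equivalent to $B_\Gamma(\sigma) \subset \overline{\cH} \ot_M B_\Lambda(\pi) \ot_M \cH$. Taking contragredients replaces $\sigma,\pi$ by $\overline{\sigma},\overline{\pi}$.

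Let $E \subset L^2(H)$ be the largest subrepresentation of $\lambda$ that belongs to $\cT$. By our assumption, Lemma \ref{lem.gamma}.3 and polar decomposition, $E \neq 0$. For $\sigma \in \cT$ and a vector $\xi_0$ of $\sigma$, the map $\xi \ot f \mapsto \langle \xi , \sigma(\,\cdot\,)\xi_0 \rangle f$ is a bounded intertwiner from $\sigma \ot \lambda$ to $\lambda$. So $E$ is invariant under multiplication by all coefficients of representations in $\cT$.

The common kernel of these representations is a normal subgroup that fixes $E$ pointwise. So it is compact, and hence trivial. The coefficients thus form a self-adjoint family that separates points, and they generate $L^\infty(H)$. Being invariant under $L^\infty(H)$ and $\lambda(H)$, the space $E$ equals $L^2(H)$.

So we have an isometric intertwiner $Y : \cH^\lambda \to \cH_\pi$. By Corollary \ref{cor.full}, $YY^* = 1 \ot p$. Restricting $\pi$ to the range of $p$, we may assume that $Y$ is unitary. We identify the Hilbert space of $\pi$ with $L^2(H)$ in an arbitrary way.

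{\bf Step 2.} We have $Y_{12} Y_{13} = Y_{13} Y_{12}$.

Let $\lambda'$ be the right regular representation of $H$. By Corollary \ref{cor.full}, there are unitaries $\lambda''_g$ and $W'$ such that
\begin{equation}\label{eq.pentagon}
Y (1 \ot \lambda'_g) = (1 \ot \lambda''_g) Y \quad\text{and}\quad Y_{12} Y_{13} W_{23} = W'_{23} Y_{12} .
\end{equation}
Both $Y_{12} Y_{13}$ and $Y_{13} Y_{12}$ intertwine $\cH^{\lambda \ot \lambda}$ with $\cH_{\pi \ot \pi}$. By Lemma \ref{lem.gamma}.3,
$$Y_{12} Y_{13} = Y_{13} Y_{12} R_{23}$$
for a unitary $R$ that commutes with all $\lambda_g \ot \lambda_g$. Note that $R_{21} = R^*$. By the first equality in \eqref{eq.pentagon}, $R \in L(H) \ovt L(H)$.

We now move $Y_{12}$ past $Y_{13} Y_{14}$ in two ways. Moving it one leg at a time gives
$$Y_{12} Y_{13} Y_{14} = Y_{13} Y_{14} Y_{12} \, R_{24} R_{23} .$$
Writing $Y_{13} Y_{14} = W'_{34} Y_{13} W_{34}^*$ gives
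$$Y_{12} Y_{13} Y_{14} = Y_{13} Y_{14} Y_{12} \, W_{34} R_{23} W_{34}^* .$$
So $(\id \ot \Delta_H)(R) = R_{13} R_{12}$, which equals $R_{12} R_{13}$ by cocommutativity. Therefore $R = \int dP_R(t) \ot \lambda_t$ for a projection valued measure $P_R$.

In particular, the slices in the first leg of $R$ generate an abelian von Neumann algebra. Since $R_{21} = R^*$, so do the slices in the second leg. The latter algebra contains $\lambda_t$ for every $t$ in the support of $P_R$. This support is conjugation invariant, because $R$ commutes with $\lambda_g \ot \lambda_g$. So it generates an abelian normal subgroup of $H$, which must be trivial. Thus $R = 1$.

{\bf Step 3.} By step~2, the slices of $Y$ in $B(\cH)$ generate an abelian von Neumann algebra. So we may view $Y$ as a measurable function with values in the unitary group of $L^2(H)$. By \eqref{eq.pentagon}, almost every value $y$ satisfies $(y \ot y) W = W'(y \ot 1)$ and $y \lambda'_g = \lambda''_g y$ for $g$ in a countable dense set. Fix such a value $y$, replace $Y$ by $(1 \ot y^*) Y$ and conjugate $\pi$ accordingly. Then $Y \in B(\cH) \ovt L(H)$ and $(\id \ot \Delta_H)(Y) = Y_{12} Y_{13}$. So $Y = \int dP(t) \ot \lambda_t$.

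The intertwining relations read
$$(v_s^* \ot 1) Y (v_s \ot 1) = (1 \ot \pi(s)) Y \quad\text{and}\quad (\rho_\gamma \ot 1) Y (\rho_\gamma^* \ot 1) = Y (1 \ot \lambda_\gamma) .$$
The first one shows that $\pi(s) \in L(H)$ and $\Delta_H(\pi(s)) = \pi(s) \ot \pi(s)$. So $\pi(s) = \lambda_{\delta(s)}$ for a homomorphism $\delta : \Lambda \to H$. The two relations now say that $(\delta,P)$ is a spectral pair.
\end{proof}

\section{Finitely many places; proof of Theorem \ref{thm.finite}}\label{sec.finite}

{\bf The self-coupling.} Put $\bN = M \ovt N$ and define $\Delta : M \to M \ovt M$ by $\Delta(v_s) = v_s \ot v_s$. Through $\Delta$, the space $L^2(M) \ot \cH$ is an $M$-$\bN$-bimodule. Then
$$\cL = \overline{\cH} \ot_M (L^2(M) \ot \cH)$$
is an $N$-$\bN$-bimodule of right dimension $1$. We identify it with $L^2(\bN)$, so that the left action is given by a unital embedding $\theta : N \to \bN$. In other words, $\theta$ is an amplification of $\Delta$. There is a partial isometry $w_0 \in M_m(\C) \ot \bN = M \ovt \cR$ such that
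\begin{equation}\label{eq.amplif}
w_0^* w_0 = (\id \ot \theta)(q) , \quad w_0 w_0^* = 1 \ot q , \quad w_0 \, (\id \ot \theta)(x) \, w_0^* = \Delta(x) \;\;\text{for } x \in M .
\end{equation}
The unitary $v_s \ot \xi \mapsto v_s \ot v_s^* \xi$ gives a second description, $\cL = \overline{\cH} \ot \cH$. In this picture, $\theta(u_\gamma)$ is $\overline{\rho}_\gamma \ot 1$, and right multiplication by $(v_s \ot u_\gamma)^*$ is $\overline{v}_s \ot v_s \rho_\gamma$. The algebra $\bN$ is the commutant of the latter operators.

\begin{lemma}\label{lem.ergodic}
Let $J \subset V$ be proper. Every bounded measurable map $f : G_J \to \bN$ satisfying $f(\gamma x) = \theta(u_\gamma) f(x) \theta(u_\gamma)^*$ is a.e.\ equal to a constant scalar.
\end{lemma}

\begin{proof}
We have $\bN \subset B(\overline{\cH}) \ovt M$. Write $f(x) = \sum_{a \in \Lambda} f_a(x) \ot v_a$. Each $f_a$ belongs to the complex conjugate of the algebra $\cP$ associated with $G_J$. Also $\overline{v}_s f_a \overline{v}_s^* = f_{sas^{-1}}$ and $\sum_a f_a^* f_a$ is bounded. By Proposition \ref{prop.lambda}, $f_a = 0$ for $a \neq e$. By Lemma \ref{lem.gamma}.2, $f_e$ is scalar.
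\end{proof}

{\bf Notations.} Fix a nonempty finite $F \subset V$. Consider the bounded operators $X : \cL \to \cL \ot L^2(G_F)$ that intertwine $\overline{v}_s \ot v_s \rho_\gamma$ with $\overline{v}_s \ot v_s \rho_\gamma \ot \lambda_{\gamma_F}$. For two such operators, $X_1^* X_2 \in \bN$. Let $\cV$ be their completion for the norm $\tau(X^* X)^{1/2}$. Then $\Gamma$ acts on $\cV$ by
$$\sigma(\gamma) X = (\theta(u_\gamma) \ot 1) \, X \, \theta(u_\gamma)^* .$$
Choose a Borel section $s : G/\Gamma \to G$ and put $c(g,x) = s(gx)^{-1} g s(x) \in \Gamma$ and $w(g,x) = \theta(u_{c(g,x)})$. The induced representation $\Pi$ of $G$ on $L^2(G/\Gamma ; \cV)$ is given by $(\Pi(g)\zeta)(gx) = \sigma(c(g,x)) \zeta(x)$.

For a compact $K \subset G_F$, let $e_K$ be the projection of $L^2(\bN)$ onto the closed span of the $v_s \ot u_h$ with $h_F \in K$. A sequence of measurable maps $y_n : G/\Gamma \to \bN$ is said to \emph{escape} if it is uniformly bounded in operator norm and $\int \|e_K y_n(x)\|_2^2 \, dx \to 0$ for every $K$. This property is preserved by taking adjoints. By approximation in $\|\cdot\|_2$, it is also preserved by multiplication with fixed elements of $\bN$.

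Take $Z$ and $\eta$ as in Proposition \ref{prop.facts}.3. For $\phi \in C(Z)$, define $f_\phi \in \ell^\infty(\Gamma)$ by $f_\phi(h) = \int \phi \, d\eta(h_F)$. Let $\cJ \subset \ell^\infty(\Gamma)$ be the ideal of functions that tend to $0$ as $h_F \to \infty$. Modulo $\cJ$, the function $f_\phi$ is invariant under right translations, and $u_\gamma f_\phi u_\gamma^* = f_{\gamma \cdot \phi}$. We let $\ell^\infty(\Gamma)$ act on the second leg of $L^2(\bN)$, and we denote by $\cS$ the linear span of the operators $a f_\phi b$ with $a,b \in \bN$.

Below, $J$ runs through the nonempty finite subsets of $V$ that contain the archimedean places of $V$.

{\bf Step 1.} Assume that $\Pi$ has no nonzero $G_{V \setminus J}$-invariant vector. Then there is a state $\omega_J$ on $B(L^2(\bN))$ that equals $\tau$ on $\bN$, vanishes on $\bN \cJ \bN$ and satisfies
\begin{equation}\label{eq.inv}
\omega_J(\theta(u_\gamma) T \theta(u_\gamma)^*) = \omega_J(T) \quad\text{for all } T \in \cS , \; \gamma \in \Gamma_J .
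\end{equation}

For $\xi \in L^2(G_F)$, define $X_\xi \in \cV$ by $X_\xi(v_s \ot u_h) = v_s \ot u_h \ot \lambda_h^* \xi$. Given a compact $K$, choose $\xi \geq 0$ with $\langle \lambda_g \xi , \xi \rangle \geq 1$ for all $g \in K$. Writing $w(g,x)_{s,h}$ for the Fourier coefficients,
$$\langle \Pi(g) X_\xi , X_\xi \rangle = \int \sum_{s,h} |w(g,x)_{s,h}|^2 \, \langle \lambda_h \xi , \xi \rangle \, dx \geq \int \|e_K w(g,x)\|_2^2 \, dx .$$
By assumption, $0$ lies in the closed convex hull of $\Pi(G_{V \setminus J}) X_\xi$. So we find $g_n \in G_{V \setminus J}$ such that $y_n(x) = w(g_n,x)^*$ escapes. Since $g_n$ commutes with $G_J$,
\begin{equation}\label{eq.commute}
y_n(gx) = w(g,x) \, y_n(x) \, w(g,g_n x)^* \quad\text{for all } g \in G_J .
\end{equation}

We claim that for every $T \in \cS$ and every unitary $z \in \bN$,
\begin{equation}\label{eq.right}
\int \bigl| \langle T(y_n(x) z) , y_n(x) z \rangle - \langle T y_n(x) , y_n(x) \rangle \bigr| \, dx \to 0 .
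\end{equation}
Take $T = a f_\phi b$ and put $y' = b y_n(x)$ and $y'' = a^* y_n(x)$. Approximate $z$ in $\|\cdot\|_2$ by a contraction $z_0 \in M \ot_{\mathrm{alg}} \C[\Gamma]$. Since $y'$ and $y''$ are bounded, $\langle f_\phi(y'z) , y''z \rangle$ is uniformly close to $\langle f_\phi(y'z_0) , y''z_0 \rangle$. Since $y'$ escapes and $f_\phi$ is right invariant modulo $\cJ$, the latter is asymptotic in $L^1(G/\Gamma)$ to $\langle f_\phi y' , y'' z_0 z_0^* \rangle$. This is uniformly close to $\langle f_\phi y' , y'' \rangle$, and \eqref{eq.right} follows.

Let $\Omega : B(L^2(\bN)) \to L^\infty(G/\Gamma)$ be a point-weak$^*$ limit point of the unital positive maps $T \mapsto \langle T y_n(\cdot) , y_n(\cdot) \rangle$. It equals $\tau$ on $\bN$ and vanishes on $\bN \cJ \bN$. For fixed $g \in G_J$, the maps $c(g,x)$ and $c(g,g_n x)$ take values in one finite set, outside a set of arbitrarily small measure, uniformly in $n$. So \eqref{eq.commute} and \eqref{eq.right} give
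$$\Omega(T)(gx) = \Omega(\theta(u_\gamma)^* T \theta(u_\gamma))(x) \quad\text{for } T \in \cS \text{ and a.e.\ $x$ with } c(g,x) = \gamma .$$
Define $\widetilde{\Omega}(T) \in L^\infty(G)$ by $\widetilde{\Omega}(T)(s(x)\gamma) = \Omega(\theta(u_\gamma) T \theta(u_\gamma)^*)(x)$. For $T \in \cS$, this function is left $G_J$-invariant, so it is a function on $G_{V \setminus J}$. Conjugating $T$ by $\theta(u_\gamma)$ translates it on the right by $\gamma$. We can thus take for $\omega_J(T)$ the average of $\widetilde{\Omega}(T)$ over $U \times K_{V \setminus J}$, where $U \subset G_J$ is any compact set of positive measure.

{\bf Step 2.} For some $J$, the representation $\Pi$ has a nonzero $G_{V \setminus J}$-invariant vector.

Otherwise, let $\omega$ be a weak$^*$ limit point of the states $\omega_J$ as $J$ increases to $V$. It satisfies \eqref{eq.inv} for all $\gamma \in \Gamma$. Since $\omega = \tau$ on $\bN$, the Cauchy--Schwarz inequality implies that $\omega$ is $\theta(N)$-central on $\cS$.

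Let $\cS_0 \subset B(\C^m \ot \ell^2(\Gamma))$ be the span of the operators $a f_\phi b$ with $a,b \in \cR$. Using \eqref{eq.amplif}, define the positive functional
$$\omega'(T) = (\tau \ot \omega)(w_0^* (1 \ot T) w_0) \quad\text{on } B(\cH) .$$
We have $1 \ot v_s T v_s^* = \Delta(v_s)(1 \ot T)\Delta(v_s)^*$. So on $q \cS_0 q$, the functional $\omega'$ is invariant under $\Ad v_s$. On $M$, it is a nonzero multiple of the trace. Again by Cauchy--Schwarz, it is $M$-central on $q \cS_0 q$.

Choose finitely many partial isometries $w_i \in \cR$, $i \geq 1$, with
\begin{equation}\label{eq.wi}
w_1 = q , \quad w_i^* w_i \leq q , \quad \textstyle\sum_i w_i w_i^* = 1 .
\end{equation}
Then $\omega''(T) = \sum_i \omega'(w_i^* T w_i)$ is $\cR$-central on $\cS_0$ and vanishes on $\cJ$. So $\phi \mapsto \omega''(f_\phi)$ is a nonzero $\Gamma$-invariant positive measure on $Z$. By density, it is $G_F$-invariant, contrary to the choice of $Z$.

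{\bf Step 3.} There is a nonzero bounded intertwiner $\cH^\lambda \to \cH_\pi$, where $\lambda$ is the regular representation of $G_F$.

Take $J$ as in step~2. The $G_{V \setminus J}$-invariant vectors of $\Pi$ correspond to the $\Gamma$-equivariant measurable maps $f : G_J \to \cV$. By Lemma \ref{lem.gamma}.1, we may take them continuous. Their values $f(e)$ form a nonzero closed $\sigma$-invariant subspace $E \subset \cV$.

For such an $f$, the map $x \mapsto f(x)^* f(x) \in L^1(\bN)$ is equivariant. Applying Lemma \ref{lem.ergodic} to its spectral projections shows that it is a constant scalar. So $X^* X = \|X\|^2 1$ for all $X \in E$. By polarization,
$$U : \cL \ot E \to \cL \ot L^2(G_F) : \zeta \ot X \mapsto X \zeta$$
is an isometry. Write $\cL = \overline{\cH} \ot \cH$ and reorder the legs. Then
$$U^* : \overline{\cH} \ot (\cH \ot L^2(G_F)) \to (\overline{\cH} \ot E) \ot \cH$$
intertwines the following three representations:
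\begin{align*}
\overline{v}_s \ot v_s \ot 1 \quad&\text{with}\quad \overline{v}_s \ot 1 \ot v_s ,\\
\overline{\rho}_\gamma \ot 1 \ot 1 \quad&\text{with}\quad \overline{\rho}_\gamma \ot \sigma(\gamma) \ot 1 ,\\
1 \ot \rho_\gamma \ot \lambda_\gamma \quad&\text{with}\quad 1 \ot 1 \ot \rho_\gamma .
\end{align*}

Let $\cK$ be the completion, for the norm $\tau(T^* T)^{1/2}$, of the space of bounded operators $T : \overline{\cH} \to \overline{\cH} \ot E$ that intertwine $\overline{\rho}$ with $\overline{\rho} \ot \sigma$. Let $\Lambda$ act on $\cK$ by $\pi(s) T = (\overline{v}_s \ot 1) T \overline{v}_s^*$. Fix an orthonormal basis $(\zeta_i)$ of $\cH$. For $\xi \in \cH \ot L^2(G_F)$, write $U^*(\,\cdot\, \ot \xi) = \sum_i T_i(\xi)(\,\cdot\,) \ot \zeta_i$. The second relation says that $T_i(\xi) \in \cK$. Also $\sum_i T_i(\xi)^* T_i(\xi) \leq \|\xi\|^2$. So
$$Y \xi = \sum_i \zeta_i \ot T_i(\xi)$$
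defines a nonzero contraction from $\cH \ot L^2(G_F)$ to $\cH \ot \cK$. The first and third relations say that $Y$ intertwines $\cH^\lambda$ with $\cH_\pi$.

Theorem \ref{thm.finite} now follows from Proposition \ref{prop.spectral}. \qed

\section{Almost all places; proofs of Theorem \ref{thm.main} and Corollary \ref{cor.main}}\label{sec.end}

Let $c_1,\ldots,c_m$ be the standard basis of $\C^m$ and put $b_l = q(c_l \ot u_e) \in \cH$. Note that $\sum_l \|b_l\|^2 = r$.

\begin{lemma}\label{lem.concentrate}
There is a finite set $S$ with $S_0 \subset S \subset V$ and with the following property. For every nonempty finite $F \subset V \setminus S$ and every spectral pair $(\delta,P)$ over $G_F$, the probability measure $\mu = r^{-1} \sum_l \langle P(\,\cdot\,) b_l , b_l \rangle$ gives mass at least $1/2$ to a single coset $t K_F$.
\end{lemma}

\begin{proof}
We call a quantity \emph{small} if it tends to $0$ as $S$ increases to $V$, uniformly in $F$ and in $(\delta,P)$. Write $K = K_F$ and normalize the Haar measure so that $\vol(K) = 1$. Then $\xi(x) = \mu(xK)^{1/2}$ defines a unit vector in $L^2(G_F)$.

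{\bf Step 1.} For every $s \in \Lambda$, the norm $\|\lambda_{\delta(s)} \xi - \xi\|$ is small.

Put $\Gamma_K = \{\gamma \mid \gamma_F \in K\}$, a subgroup containing $\Gamma_S$. Equip the commutant of $\rho(\Gamma_K)$ on $\C^m \ot \ell^2(\Gamma)$ with its canonical trace and the corresponding norm $\|\cdot\|_2$. This algebra contains $\cR$, the projections $P(xK)$, and the projection $p_K$ onto $\C^m \ot \ell^2(\Gamma_K)$. We have
$$\xi(x) = r^{-1/2} \|P(xK) p_K\|_2 \quad\text{and}\quad (\lambda_{\delta(s)} \xi)(x) = r^{-1/2} \|P(xK) v_s p_K\|_2 .$$
Also $\|P(xK) p_K v_s\|_2 = \|P(xK) p_K q\|_2$. Since the $P(xK)$ are orthogonal,
$$\|\lambda_{\delta(s)} \xi - \xi\| \leq r^{-1/2} \bigl( \|[v_s,p_K]\|_2 + \|[q,p_K]\|_2 \bigr) .$$
For $y \in \cR$, the quantity $\|[y,p_K]\|_2^2$ is at most twice the sum of the squared Hilbert--Schmidt norms of the Fourier coefficients of $y$ outside $\Gamma_S$. So it is small.

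{\bf Step 2.} There is a $K$-invariant vector $\xi' \in L^2(G_F)$ such that $\int \|\lambda_t^* \xi - \xi'\|^2 \, d\mu(t)$ is small.

Consider the operators $X : \C^m \ot \ell^2(\Gamma) \to \C^m \ot \ell^2(\Gamma) \ot L^2(G_F)$ that intertwine $\rho$ with $\rho \ot \lambda$. They form an $\cR$-bimodule, now normed by $\|X\|_2 = \tau(X^* X)^{1/2}$. It contains the operators
$$D_\zeta(c \ot u_h) = c \ot u_h \ot \lambda_h^* \zeta , \quad \zeta \in L^2(G_F) ,$$
which satisfy $u_\gamma D_\zeta u_\gamma^* = D_{\lambda_\gamma \zeta}$. Under conjugation by $\Gamma$, the elements commuting with $M_m(\C)$ span the representation $\ell^2(\Gamma) \ot \lambda$, where $\Gamma$ acts on $\ell^2(\Gamma)$ by conjugation. The $D_\zeta$ form the summand at the identity element.

By Proposition \ref{prop.facts}, parts 4 and 5, we therefore find a finite set $\mathcal{F} \subset \cR$ and $\kappa' > 0$, both independent of $F$, with the following property. Every $X$ lies within distance $\kappa' \max_{y \in \mathcal{F}} \|yX - Xy\|_2$ of some $D_{\xi'}$ with $\xi'$ invariant under $K$.

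Take $Y$ as in \eqref{eq.Y} and define $X \zeta = Y^*(q\zeta \ot \xi)$. By step~1, $\|v_s X - X v_s\|_2$ is small for every $s$. We have $\|yX\|_2 = \|Xy\|_2 = \|y\|_2$ for all $y \in M$. So $\|yX - Xy\|_2$ is small for every $y \in M$. With $w_i$ as in \eqref{eq.wi}, put $\widetilde{X} = \sum_i w_i X w_i^*$. For $y \in \cR$,
$$y \widetilde{X} - \widetilde{X} y = \sum_{i,j} w_i \, [w_i^* y w_j , X] \, w_j^*$$
is small. So $\|\widetilde{X} - D_{\xi'}\|_2$ is small for some $K$-invariant $\xi'$.

In particular, $\|X b_l - D_{\xi'} b_l\|$ is small for each $l$. Since $\xi'$ is fixed by $\Gamma_S$, also $\|D_{\xi'} b_l - b_l \ot \xi'\|$ is small. Because $X b_l = \int dP(t) b_l \ot \lambda_t^* \xi$, step~2 follows.

{\bf Step 3.} We conclude with the usual argument for approximately idempotent measures. Put $\eps = 1/100$. Take $S$ so large that $E_0 = \{t \mid \|\lambda_t^* \xi - \xi'\| \leq \eps\}$ always satisfies $\mu(E_0) \geq 1 - \eps$. Fix $t_0 \in E_0$ and put
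$$\xi_0 = \lambda_{t_0}^* \xi , \qquad d(g) = \|\lambda_g \xi_0 - \xi_0\| , \qquad E = t_0^{-1} E_0 K .$$
Then $d \leq 2\eps$ on $E$ and $\int_E \xi_0^2 \geq 1 - \eps$. If $d(g) \leq 1/4$, then $\int_{gE} \xi_0^2 \geq 1/2 - \eps$. So $gE$ meets $E$, and hence $d(g) \leq 4\eps$. It follows that $\{g \mid d(g) \leq 1/4\}$ is a subgroup. It is compact, since coefficients of $\lambda$ vanish at infinity, and it contains $E \supset K$. By maximality of $K$, we get $E = K$. Thus $\mu(t_0 K) \geq 1 - \eps$.
\end{proof}

From now on, fix $S$ as in Lemma \ref{lem.concentrate} and put $I = V \setminus S$ and $H = G_I$. So $G = H \times G_S$.

\begin{proposition}\label{prop.tail}
There is a spectral pair over $H$.
\end{proposition}

\begin{proof}
Let $F_n$ be finite sets increasing to $I$ and write $K_n = K_{F_n}$. Take spectral pairs $(\delta_n,P_n)$ over $G_{F_n}$ by Theorem \ref{thm.finite}, and cosets $t_n K_n$ by Lemma \ref{lem.concentrate}. Along a free ultrafilter, let $a$ be the weak limit of $P_n(t_n K_n)$. Then $\sum_l \langle a b_l , b_l \rangle \geq r/2$, so $a \neq 0$. Let $\Lambda_S$ be the subgroup of all $s \in \Lambda$ such that $\delta_n(s)$ fixes $t_n K_n$ for almost all $n$ with respect to the ultrafilter. The operator $a$ commutes with $v(\Lambda_S)$ and with $\rho(\Gamma_S)$.

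Restrict the unitary $Y_n$ given by \eqref{eq.Y} to $\cH \ot \ell^2(G_{F_n}/K_n)$. Its matrix entry at $(xK_n , yK_n)$ is $P_n(x K_n y^{-1})$. Consider the matrix indexed by $\Lambda/\Lambda_S \times \Gamma/\Gamma_S$ with entries
$$Y_{s\Lambda_S , \gamma\Gamma_S} = v_s \rho_\gamma \, a \, \rho_\gamma^* v_s^* = \lim_n P_n(\delta_n(s) t_n K_n \gamma^{-1}) .$$
Each finite submatrix is a weak limit of submatrices of the $Y_n$. So $Y$ is a nonzero contraction. By construction, it intertwines $\cH^\sigma$ with $\cH_\pi$, where $\sigma$ and $\pi$ are the quasi-regular representations on $\ell^2(\Gamma/\Gamma_S)$ and $\ell^2(\Lambda/\Lambda_S)$. Since $\Gamma/\Gamma_S = H/K_I$, the representation $\sigma$ is contained in the regular representation of $H$. So Proposition \ref{prop.spectral} applies.
\end{proof}

\begin{proposition}\label{prop.atom}
If $(\delta,P)$ is a spectral pair over $H$, then $P$ has an atom.
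\end{proposition}

\begin{proof}
Assume that $P$ has no atoms. We construct a $G_S$-invariant probability measure on the space $Z$ given by Proposition \ref{prop.facts}.3 for $F = S$.

On $\cK = L^2(H ; \cH)$, define $(U_\gamma \xi)(x) = \rho_\gamma \xi(\gamma^{-1} x)$. The algebra $\cP$ is the commutant of $L^\infty(H)$ and the $U_\gamma$. We let $B(\cH)$ act on $\cK$ by constant functions. For a Borel set $E \subset H$, define the projection $Q(E) \in \cP$ by $Q(E)(x) = P(Ex^{-1})$. Then $v_s Q(E) v_s^* = Q(\delta(s)E)$ and $\Tr(Q(E)) = \vol(E)$. Choose compact open subgroups $L_n < H$ decreasing to $\{e\}$, and let $\Theta$ be a point-weak$^*$ limit point of the maps
$$\Theta_n : B(\cK) \to B(\cK) : \Theta_n(T) = \sum_{yL_n \in H/L_n} Q(yL_n) \, T \, Q(yL_n) .$$
The map $\Theta$ is unital, completely positive and $L^\infty(H)$-bimodular. It commutes with all $\Ad v_s$ and all $\Ad U_\gamma$. For compact $E$, every $\Theta_n$ preserves the finite normal functional $\Tr(Q(E) \,\cdot\, Q(E))$ on $\cP$. Hence so does $\Theta$. These functionals form a faithful family, so the restriction of $\Theta$ to $\cP$ is normal.

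{\bf Step 1.} If $f \in \ell^\infty(\Gamma)$ tends to $0$ as $h_S \to \infty$, then $\Theta(qfq) = 0$.

First take $b \in \cH$, and let $T_b$ be the rank one operator $\langle \,\cdot\, , b \rangle b$. For $\xi \in \cK$,
$$\langle \Theta_n(T_b) \xi , \xi \rangle \leq \int_H \|\xi(x)\|^2 \, \max_y \langle P(yL_n x^{-1}) b , b \rangle \, dx .$$
This tends to $0$ because $P$ has no atoms. So $\Theta(q 1_A q) = 0$ for every finite $A \subset \Gamma$.

Next let $A = \{h \in \Gamma \mid h_S \in B\}$ with $B \subset G_S$ compact. For compact $E,E' \subset H$, the set $A_0 = \{h \in A \mid h_I \in E'E^{-1}\}$ is finite. As functions of $(x,h) \in H \times \Gamma$,
$$1_E(x) \, 1_A(h) \leq 1_{A_0}(h) + 1_{H \setminus E'}(hx) .$$
After compression by $q$, the last term belongs to $\cP$ and decreases to $0$ as $E'$ increases to $H$. By normality, $1_E \, \Theta(q 1_A q) = 0$ for all $E$. Step~1 follows.

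{\bf Step 2.} For $\phi \in C(Z)$, put $f'_\phi(h) = \int \phi \, d\eta(h_S^{-1})$ and $\Xi(\phi) = \Theta(q f'_\phi q)$. Then $\Xi(\phi)$ commutes with $M$, and $U_\gamma \Xi(\phi) U_\gamma^* = \Xi(\gamma \cdot \phi)$.

Modulo the functions of step~1, we have $\rho_\gamma f'_\phi \rho_\gamma^* = f'_{\gamma \cdot \phi}$ and $u_\gamma f'_\phi u_\gamma^* = f'_\phi$. The first equality gives the equivariance of $\Xi$. Let $\psi$ be a normal state on $B(\cK)$ and put $\omega(T) = \psi(\Theta(qTq))$. By step~1 and the second equality,
$$\omega(a f'_\phi a^*) = \omega(f'_\phi \, a a^*) \quad\text{for all } a \in M_m(\C) \ot \C[\Gamma] .$$
Since $\omega$ is normal on $\cR$, the Cauchy--Schwarz inequality extends this formula to all $a \in \cR$. Taking $a = v_s$, we get $v_s \Xi(\phi) v_s^* = \Xi(\phi)$.

{\bf End of the proof.} By step~2, $\Xi$ takes values in $B(L^2(H)) \ovt M'$. Slicing with the trace of $M'$ gives a unital positive map $\Xi_0 : C(Z) \to B(L^2(H))$ such that $\lambda_\gamma \Xi_0(\phi) \lambda_\gamma^* = \Xi_0(\gamma \cdot \phi)$. Fix a unit vector $\xi_0 \in L^2(H)$. The continuous function
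$$H \times G_S \to \C : (t,g) \mapsto \langle \lambda_t \, \Xi_0(g^{-1} \cdot \phi) \, \lambda_t^* \xi_0 , \xi_0 \rangle$$
is right $\Gamma$-invariant. Its integral over $G/\Gamma$ defines a $G_S$-invariant state on $C(Z)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Propositions \ref{prop.tail} and \ref{prop.atom}, we have a spectral pair $(\delta_1,P)$ over $H$ and a point $t \in H$ with $\cH_t = P(\{t\})\cH \neq 0$. Since $\Lambda \times \Gamma$ acts irreducibly, $\cH$ is the direct sum of the spaces $P(\{t'\})\cH$ over $t' \in \delta_1(\Lambda) t \Gamma$.

The group $\Gamma$ acts freely on this double coset. So $r$ equals $\dim \cH_t$ times the number of $\Gamma$-orbits. In particular, $r$ is an integer and $\cH_t$ is finite dimensional. The kernel of $\delta_1$ preserves $\cH_t$ and acts on $\cH$ by a multiple of its regular representation. So it is finite, and hence trivial because $\Lambda$ is icc. Then $1/r$ equals $\dim \cH_t$ times the number of $\Lambda$-orbits.

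It follows that $r = 1$, that $\dim \cH_t = 1$ and that $\delta_1(\Lambda) t = t \Gamma$. So $\delta(s) = t^{-1} \delta_1(s) t$ defines an isomorphism of $\Lambda$ onto $\Gamma$. Identify $\cH = L^2(N)$ and choose a unit vector $w \in \cH_t$. The vectors $w u_\gamma$ are orthonormal, so $w$ is a unitary element of $N$. Both $\Phi(v_s) w$ and $w u_{\delta(s)}$ span $P(\{\delta_1(s) t\})\cH$. Thus $\Phi(v_s) = \chi(s) \, w u_{\delta(s)} w^*$ for scalars $\chi(s) \in \T$, and $\chi$ is necessarily a character.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
By \cite{BT73}, the group $\PSL_n(k)$ determines $n$ and $k$, and the automorphism group of $\PSL_2(\Q)$ is $\operatorname{PGL}_2(\Q)$. The group $\PSL_n(k)$ is perfect, so it has no nontrivial characters. An automorphism of an icc group that is inner on the group factor is inner. So 1 and 2 follow from Theorem \ref{thm.main}.

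Since $\Gamma$ has trivial amenable radical, $C^*_r(\Gamma)$ has a unique tracial state \cite{BKKO14}. So every isomorphism $C^*_r(\Lambda) \cong C^*_r(\Gamma)$ extends to the von Neumann algebras, and 3 follows.
\end{proof}

\end{document}
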